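\documentclass[12pt,reqno]{amsart}
\usepackage[margin=0.8in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bone}{\mathbf{1}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\msc}{m_{\mathsf{sc}}}
\newcommand{\convd}{\xrightarrow{d}}
\newcommand{\convp}{\xrightarrow{p}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\rk}{rk}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{definition}{Definition}[section]
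\newtheorem{example}{Example}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[Spectra of exponential random graphs]{Tracy--Widom law and a BBP transition for exponential random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the spectral edges of the dense exponential random graph model, a Gibbs measure on graphs with dependent edges. Let $A$ be the adjacency matrix, $\hat p$ the observed edge density and $\hat\sigma^2=\hat p(1-\hat p)$. We prove that
\[
\lambda_2(A)=2\hat\sigma\sqrt n-\hat p+\tau(\hat p)+\hat\sigma n^{-1/6}\xi_n,
\]
where $\xi_n$ converges to the GOE Tracy--Widom law and $\tau$ is an explicit polynomial determined by the triangles in the Hamiltonian. The joint law of finitely many eigenvalues at either edge is also that of the GOE. This holds at every ferromagnetic parameter, including critical points and points of phase coexistence. It also holds for interactions of any sign in the replica symmetric regime, under a one-vertex stability condition. For the centred adjacency matrix we find a Baik--Ben Arous--P\'ech\'e (BBP) transition: two outliers appear exactly when an explicit two-star coefficient exceeds $1/2$, which never happens in a ferromagnetic model. The proofs adapt the edge-by-edge replacement and the ANOVA-type decomposition that Mukherjee, Pal and Talukdar used for random hypergraphs.
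\end{abstract}

\maketitle

\section{Introduction}

\subsection{Exponential random graphs}
Identify a simple graph on $[n]=\{1,\dots,n\}$ with its adjacency matrix $A$. For a finite graph $F$, let $t(F,A)$ be the proportion of maps $V(F)\to[n]$ that send edges to edges. Fix non-empty graphs $F_1,\dots,F_m$ without isolated vertices and real numbers $\beta_1,\dots,\beta_m$. The \emph{exponential random graph model} (ERGM) is the probability measure
\begin{equation}\label{eq:ergm}
\bbP(A)\propto\exp\big(n^2T(A)\big),\qquad T=\sum_{k=1}^m\beta_k\,t(F_k,\cdot).
\end{equation}
It is a standard model for networks with clustering. It is called \emph{ferromagnetic} if $\beta_k\ge0$ whenever $F_k$ has at least two edges.

Put $I(x)=x\log x+(1-x)\log(1-x)$. Chatterjee and Diaconis \cite{CD13} proved that a sample from \eqref{eq:ergm} is close in cut distance to a maximiser of
\[
\cV(f)=T(f)-\frac12\int I(f)
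\]
over graphons $f:[0,1]^2\to[0,1]$. In the \emph{replica symmetric regime} all maximisers are constant. The model then resembles an Erd\H{o}s--R\'enyi graph on the macroscopic scale, which gives $\lambda_2(A)=o_P(n)$.

\subsection{Preliminaries on random matrices}
We list the eigenvalues of a symmetric matrix as $\lambda_1\ge\lambda_2\ge\cdots$. The Stieltjes transform $\msc$ of the standard semi-circle law satisfies $\msc^2+z\msc+1=0$. For the Gaussian Orthogonal Ensemble (GOE) with off-diagonal variance $1/n$, the variables $n^{2/3}(\lambda_a-2)$ converge jointly to a sequence $\xi_1>\xi_2>\cdots$ that tends to $-\infty$. Each $\xi_a$ has a continuous law, and $\xi_1$ has the Tracy--Widom law \cite{TW96}.

For the Erd\H{o}s--R\'enyi graph with fixed density $p$, F\"uredi and Koml\'os \cite{FK81} located the edge of the bulk at $2\sqrt{np(1-p)}$. The fluctuations there are those of the GOE \cite{EKYY12}. This edge law underlies the spectral goodness-of-fit tests for networks in \cite{BS16,Lei16}.

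\subsection{Note on asymptotic notation}
An event holds \emph{with overwhelming probability} if it fails with probability $O(n^{-D})$ for every $D$. We write $X\prec Y$, or $X=O_\prec(Y)$, if for every $\epsilon>0$ the bound $|X|\le n^\epsilon Y$ holds with overwhelming probability, uniformly in all vertex labels. All variables to which we apply this notation inside an expectation are bounded by a power of $n$, so such bounds pass to expectations. Constants $c,C>0$ do not depend on $n$.

\subsection{Our problem}
Does the Erd\H{o}s--R\'enyi edge law survive the dependence in \eqref{eq:ergm}? As far as we know, even the first order behaviour of $\lambda_2(A)$ has been open. We answer the question at the scale of the fluctuations.

Suppose that $F_k$ has $e_k$ edges, $w_k$ two-stars (pairs of adjacent edges) and $t_k$ triangles. Define
\begin{equation}\label{eq:alphatau}
\alpha(p)=2p(1-p)\sum_k\beta_kw_kp^{e_k-2},\qquad
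\tau(p)=6p^2(1-p)^2\sum_k\beta_kt_kp^{e_k-3}.
\end{equation}
Let $\hat p$ be the number of edges divided by $\binom n2$, and let $\hat\sigma^2=\hat p(1-\hat p)$. The following is a special case of Theorem~\ref{thm:edge}.

\begin{theorem}
For every ferromagnetic ERGM,
\[
\frac{n^{1/6}}{\hat\sigma}\Big(\lambda_2(A)-2\hat\sigma\sqrt n+\hat p-\tau(\hat p)\Big)\convd\xi_1 .
\]
\end{theorem}

When $\tau\neq0$, the correction exceeds the fluctuations by a factor $n^{1/6}$. So the Erd\H{o}s--R\'enyi centring is wrong, but the limit law is unchanged.

Our starting point is the work of Mukherjee, Pal and Talukdar \cite{MPT24} on adjacency matrices of $r$-uniform Erd\H{o}s--R\'enyi hypergraphs. They replace the hyperedge variables by Gaussians one at a time. They then split the Gaussian matrix, as in an analysis of variance (ANOVA), into a grand mean, vertex effects and a GOE residual. The vertex effects inflate the variance of the row sums by a factor $r-1$ and cause a BBP transition \cite{BBP05} at $r=3$.

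An ERGM has no independent variables to replace, so we resample each edge given all the others. The linear part of the resulting equations is triangular with respect to the three ANOVA components, and this lets us solve them. Compressing $A$ to $\bone^\perp$ removes the grand mean and the vertex effects exactly. Of all the interactions, only the triangle then affects the edge of the spectrum, and it acts as a translation. The vertex effects reappear in Theorem~\ref{thm:bbp}, where $1/(1-\alpha)$ takes the place of $r-1$.

\subsection{Related works on exponential random graphs}
Mixing and concentration are studied in \cite{BBS11,CDey10,GN24,BNN24}. Limit theorems for edge counts, subgraph counts and degrees appear in \cite{BCM24,MX23,Win25,FLSW25,MW26,LLL26}, and critical fluctuations in \cite{LSSX26,MZ26}. The factor $1/(1-\alpha)$ in the variance of a degree was found in \cite{MX23,Win25}. The role of two-stars and triangles as second order terms was identified in \cite{DF24,FLSW25}.

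The closest results with spectral consequences are the couplings of Reinert and Ross \cite{RR19} and Winstein \cite{Win26}. A non-critical ferromagnetic phase can be coupled with an Erd\H{o}s--R\'enyi graph so that $O(n^{3/2})$ edges differ on average. By the Hoffman--Wielandt inequality this gives the semi-circle law for such a phase, so that law is not new there. At the edge, the same inequality gives only $\lambda_2(A)=O_P(n^{3/4})$.

We use several known devices. Lemma~\ref{lem:moment} is a form of Chatterjee's method for concentration \cite{Cha07,CDey10}. Conditioning on all but one vertex was used for ERGMs in \cite{BNN24}. Auxiliary Gaussian variables are classical for mean-field models; see \cite{MX23} for the two-star model.

\subsection{Related works on matrices with dependent entries}
Local laws and edge universality for correlated matrices are proved in \cite{EKS19,AEKS20,AC19}, under assumptions on the decay of correlations. In those results the first two moments of the entries determine the position of the edge. Here the shift $\tau$ comes from the joint third moment of the three sides of a triangle. The semi-circle law of \cite{GNT15} requires each entry to have conditional mean zero given the others, whereas the conditional means drive all the effects found here. Comparison with a moving edge was used for sparse matrices by Lee and Schnelli \cite{LS18}. Our resolvent bound follows the Schur complement argument of \cite{ESY09}.

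\subsection{Organisation of the paper}
Section~\ref{sec:main} states the results and gives examples. Section~\ref{sec:proofs} proves them. Appendix~\ref{sec:aux} records the results we quote and two facts from matrix analysis.

\section{Main results}\label{sec:main}

\subsection{The replica symmetric regime}
The restriction of $\cV$ to constants is $L(x)=\sum_k\beta_kx^{e_k}-\frac12I(x)$. Its maximisers form a compact set $\cP\subset(0,1)$, on which $L'=0$ and $L''\le0$. Define
\[
\psi_p(q)=\sum_k\beta_k\sum_{a\in V(F_k)}q^{\deg a}\,p^{\,e_k-\deg a}-I(q),\qquad q\in[0,1].
\]
This is the free energy of one vertex joined with density $q$ to a graph of density $p$. For $p\in\cP$ we have $\psi_p'(p)=0$ and $\psi_p''(p)=(\alpha(p)-1)/(p(1-p))$.

\begin{assumption}[Replica symmetry and one-vertex stability]\label{ass:rs}
Every maximiser of $\cV$ is constant. For each $p\in\cP$ we have $\alpha(p)<1$, and $p$ is the only maximiser of $\psi_p$.
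\end{assumption}

We allow $\cP$ to have several points, and we allow $L''(p)=0$.

\begin{example}[Ferromagnetic models]\label{ex:ferro}
These always satisfy Assumption~\ref{ass:rs}. Maximisers are constant by \cite[Theorem 4.1]{CD13}. The inequality $q^dp^{e-d}\le\frac deq^e+(1-\frac de)p^e$ gives
\[
\psi_p(q)-\psi_p(p)\le2\big(L(q)-L(p)\big)\le0 .
\]
For $q\ne p$ the first inequality is strict if some $F_k$ with $e_k\ge2$ has $\beta_k>0$, since $F_k$ has a vertex with $0<\deg a<e_k$. Otherwise $L$ is strictly concave and the second inequality is strict. Finally, $w_k\le\binom{e_k}2$ and $L''(p)\le0$ give $\alpha(p)\le1/2$.
\end{example}

\begin{example}[The edge--triangle model]
Let $T=\beta_1t(K_2,\cdot)+\beta_2t(K_3,\cdot)$, so that $\tau(p)=6\beta_2p^2(1-p)^2$. For $\beta_2<0$ the function $\psi_p$ is strictly concave and $\alpha<0$. Hence Assumption~\ref{ass:rs} holds whenever all maximisers of $\cV$ are constant. By \cite[Theorems 4.1 and 6.2]{CD13}, this includes the half-plane $\beta_2>-1/3$.
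\end{example}

\subsection{Fluctuations of the edge eigenvalues}

\begin{theorem}[Edge universality]\label{thm:edge}
Under Assumption~\ref{ass:rs}, for every fixed $K$,
\begin{align*}
\frac{n^{1/6}}{\hat\sigma}\Big(\lambda_{a+1}(A)-2\hat\sigma\sqrt n+\hat p-\tau(\hat p)\Big)_{a\le K}&\convd(\xi_a)_{a\le K},\\
-\frac{n^{1/6}}{\hat\sigma}\Big(\lambda_{n+1-a}(A)+2\hat\sigma\sqrt n+\hat p-\tau(\hat p)\Big)_{a\le K}&\convd(\xi_a)_{a\le K}.
\end{align*}
\end{theorem}

\begin{remark}
Both edges move in the same direction and by the same amount. Centring with the observed density is what allows one statement to cover critical points and coexistence.
\end{remark}

\subsection{Outliers of the centred matrix}
Put $\hat H=(A-\hat p(\bone\bone^\top-I))/(\hat\sigma\sqrt n)$, and
\[
\Lambda(a)=\begin{cases}2&\text{if }a\le1/2,\\ (a(1-a))^{-1/2}&\text{if }1/2<a<1.\end{cases}
\]

\begin{theorem}[BBP transition]\label{thm:bbp}
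Under Assumption~\ref{ass:rs}, the empirical spectral distribution of $\hat H$ converges weakly in probability to the standard semi-circle law. Further, $\lambda_2(\hat H)\convp2$, $\lambda_{n-1}(\hat H)\convp-2$, and
\[
\lambda_1(\hat H)-\Lambda(\alpha(\hat p))\convp0,\qquad\lambda_n(\hat H)+\Lambda(\alpha(\hat p))\convp0 .
\]
\end{theorem}

By Example~\ref{ex:ferro}, ferromagnetic models have no outliers. Both sides of the transition occur once signs are mixed.

\begin{example}
Let $\wedge$ be the two-star and $2K_2$ a pair of disjoint edges. Take $T=\beta\,(t(\wedge,\cdot)-t(2K_2,\cdot))$ with $\beta<2$. Write $f-\frac12=f_0+f_1(x)+f_1(y)+f_2(x,y)$ in its orthogonal ANOVA decomposition. Then $T(f)=\beta\|f_1\|_2^2$, and Pinsker's inequality gives
\[
\cV(f)-\cV(\tfrac12)\le-f_0^2-(2-\beta)\|f_1\|_2^2-\|f_2\|_2^2 .
\]
Also $\psi_{1/2}(q)-\psi_{1/2}(\frac12)\le(\beta-2)(q-\frac12)^2$ and $\alpha(\frac12)=\beta/2$. So Assumption~\ref{ass:rs} holds, and there are outliers exactly when $1<\beta<2$.
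\end{example}

\begin{remark}
We do not treat non-constant maximisers, gap statistics in the bulk, or the fluctuations of the outliers.
\end{remark}

\section{Proofs}\label{sec:proofs}

\subsection{Reduction to regular models}
Let $\bbP_p$ be the Erd\H{o}s--R\'enyi law and $I_p(x)=I(x)-I(p)-I'(p)(x-p)$. Put
\[
W=A-p(\bone\bone^\top-I),\qquad\sigma^2=p(1-p),\qquad h=\frac1{\sigma\sqrt n},\qquad H=hW .
\]
We discard isolated vertices of small graphs $F$, and write $v(F)$, $e(F)$ and $\rk(F)$ for the numbers of vertices, of edges, and of edges in a spanning forest. For a set $S$ of pairs in $[n]$, let $W_S=\prod_{e\in S}W_e$.

Let $x_F$ be the average of $W_{\phi(F)}$ over injections $\phi:V(F)\to[n]$. Let $x_F^a(i)$ be the same average subject to $\phi(a)=i$. For an edge $ab$ of $F$, let $x_F^{ab}(i,j)$ be the average of $W_{\phi(F-ab)}$ subject to $\phi(a)=i$ and $\phi(b)=j$. We call $a$ and $b$ \emph{roots}.

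\begin{definition}
Fix a finite family of non-empty graphs $F$. A \emph{regular model} is a sequence of laws
\begin{equation}\label{eq:regular}
\bbP(A)\propto e^{U(A)}\bbP_p(A),\qquad U=n(n-1)\sum_Fu_Fx_F,
\end{equation}
with $p\to p_*\in(0,1)$ and $u_F\to u_F^*$, possibly along a subsequence of $n$, such that:
\begin{enumerate}
\item[(R1)] $u_{K_2}=O(1/n)$;
\item[(R2)] $\sum_Fu_F^*\,t(F,f-p_*)<\frac12\int I_{p_*}(f)$ for every graphon $f$ other than $p_*$;
\item[(R3)] $\omega(x):=\sum_{d\ge2}u^*_{K_{1,d}}x^d<I_{p_*}(p_*+x)$ whenever $x\ne0$ and $p_*+x\in[0,1]$;
\item[(R4)] $\alpha:=2\sigma^2u_\wedge$ and $\gamma:=2\alpha+4\sigma^2u_{2K_2}$ have limits smaller than $1$.
\end{enumerate}
In a regular model we also put $\tau=6\sigma^4u_\triangle$.
\end{definition}

Regularity is preserved when $U$ is replaced by $sU$, for any convergent sequence $s\in[0,1]$. By passing to subsequences, the estimates below therefore hold uniformly in $s$.

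\begin{lemma}\label{lem:reduction}
It suffices to prove Theorems~\ref{thm:edge} and \ref{thm:bbp} for regular models, with $p,\sigma,\alpha,\tau,H$ in place of $\hat p,\hat\sigma,\alpha(\hat p),\tau(\hat p),\hat H$.
\end{lemma}

\begin{proof}
Let $X_n=t(K_2,A)+\zeta/(\sqrt2\,n)$, with $\zeta$ an independent standard Gaussian. Given $X_n=y$, the graph is an ERGM with Hamiltonian $T-(t(K_2,\cdot)-y)^2$; note that $t(K_2,\cdot)^2=t(2K_2,\cdot)$. By Lemma~\ref{lem:ldp}, the distance from $X_n$ to $\cP$ tends to zero in probability. Since $\cP$ is compact, it is enough to treat the conditional laws along deterministic sequences $y\to p_*\in\cP$.

As $L''(p_*)\le0$, the equation $L'(p)=2(p-y)$ has a solution $p\to p_*$. Substitute $A_{ij}=p+W_{ij}$ in the Hamiltonian. Non-injective maps contribute injective densities of quotient graphs, with coefficients $O(1/n)$. Also $\log\bbP_p(A)=\text{const}+\binom n2I'(p)x_{K_2}$. So the conditional law has the form \eqref{eq:regular}, with $u_{K_2}=L'(p)-2(p-y)+O(1/n)=O(1/n)$ and
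\[
u_F=\sum_k\beta_kp^{e_k-e(F)}\,\#\{\text{copies of $F$ in }F_k\}-\mathbf 1_{\{F=2K_2\}}+O(1/n)\qquad(F\ne K_2).
\]
Hence $\alpha=\alpha(p)+O(1/n)$, $\tau=\tau(p)+O(1/n)$ and $\gamma\to1+2p_*(1-p_*)(L''(p_*)-2)<1$. Condition (R2) says that $p_*$ is the only maximiser of $\cV(f)-(\int f-p_*)^2$, and (R3) says that it is the only maximiser of $\psi_{p_*}$. Finally, Lemma~\ref{lem:rank} below gives $\hat p-p\prec1/n$, so exchanging $p$ and $\hat p$ affects neither theorem.
\end{proof}

From now on we work in a regular model. Its law is invariant under relabelling of the vertices.

\subsection{Conditional edge probabilities}
For a pair $e$, let $\Delta_ef=f|_{A_e=1}-f|_{A_e=0}$, and let $\Delta_S=\prod_{e\in S}\Delta_e$. Counting injections gives, for non-empty $S$ of bounded size,
\begin{equation}\label{eq:DU}
|\Delta_SU|\le Cn^{2-v(S)},\qquad\Delta_{ij}U=\sum_Fu_F\sum_{(a,b):\,ab\in E(F)}x_F^{ab}(i,j).
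\end{equation}
The conditional probability of the edge $e$, given all other pairs, is $\pi_e=p+\Gamma_e$, where
\[
\Gamma_e=g(\Delta_eU),\qquad g(y)=\frac{p\exp(y)}{1-p+p\exp(y)}-p=\sigma^2y+O(y^2).
\]
Put $\Xi_e=A_e-\pi_e$, so that $W_e=\Xi_e+\Gamma_e$. Resampling $A_e$ gives, for every function $f$,
\begin{equation}\label{eq:stein}
\bbE[\Xi_ef]=\bbE[\pi_e(1-\pi_e)\Delta_ef].
\end{equation}
Since $\pi_e$ is bounded away from $0$ and $1$, a bound that holds with overwhelming probability still does so after a prescribed bounded set of pairs is modified.

Let $A^{(i)}$ be the graph with vertex $i$ removed. The terms of $U$ that involve $i$ add up to
\[
U_i=(n-1)\sum_Fu_F\sum_{a\in V(F)}x_F^a(i).
\]
We have $\bbE_p[U_i\mid A^{(i)}]=0$. By Jensen's inequality the conditional normalising constant is at least $1$, so for every event $\mathcal E$,
\begin{equation}\label{eq:cavity}
\bbP(\mathcal E\mid A^{(i)})\le\bbE_p\big[e^{U_i}\mathbf 1_{\mathcal E}\mid A^{(i)}\big].
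\end{equation}
We use the abbreviations
\[
d_i=\frac1n\sum_kW_{ik},\qquad\bar d=\frac1n\sum_id_i,\qquad c_{ij}=\frac1n\sum_kW_{ik}W_{jk}\quad(i\neq j).
\]

\begin{lemma}\label{lem:moment}
Let $Q$ be an average of terms $\Xi_ef$, where $e$ and $f$ may vary from term to term. Suppose that each term satisfies $|f|\le1$, $|\Delta_ef|\le\theta$ and $|\Delta_eQ|\le\theta$, with $\theta\le1$. Then $\bbE Q^{2k}\le C_k\theta^k$ for all $k$. In particular $Q\prec\sqrt\theta$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:stein} to each term of $\bbE[Q\cdot Q^{2k-1}]$. As $|Q|\le1$, this gives $\bbE Q^{2k}\le C_k\theta\,\bbE(|Q|+\theta)^{2k-2}$. Now use induction.
\end{proof}

\begin{lemma}\label{lem:field}
We have $\max_e|\Gamma_e|\prec n^{-1/2}$, and hence $\Delta_eU\prec n^{-1/2}$.
\end{lemma}

\begin{proof}
Write $\|\Gamma\|=\max_e|\Gamma_e|$ and $\|W\|_\square=n^{-2}\max_{B,B'\subseteq[n]}|\sum_{B\times B'}W_{ij}|$.

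\emph{Step 1: for each $\epsilon>0$, we have $\|\Gamma\|\le\epsilon$ with overwhelming probability.}
Uniformly in $A$, both $n^{-2}U-\sum_Fu_F^*t(F,A-p_*)$ and $n^{-2}\log(\bbP_p/\bbP_{p_*})$ tend to zero. Also $\bbE_pe^U\ge1$. So (R2) and Lemma~\ref{lem:ldp} give $\bbP(\|W\|_\square>\epsilon_0)\le e^{-cn^2}$ for each $\epsilon_0>0$.

If an edge of $F$ contains no root, then the rooted average is $O(\|W\|_\square+1/n)$. To see this, fix the images of all other vertices and sum over the two ends of that edge. For $x_F^a(i)$, only the cut norm of $W$ with vertex $i$ removed is needed. If every edge contains $a$, then $F=K_{1,d}$ and $x_F^a(i)=d_i^d+O(1/n)$. Thus, when that cut norm is at most $\epsilon_0$,
\[
U_i\le n\big(\omega(d_i)+C\epsilon_0+o(1)\big).
\]
Now use \eqref{eq:cavity}. By Chernoff's bound and (R3), the event $|d_i|>\epsilon_1$ has exponentially small probability if $\epsilon_0$ is small enough in terms of $\epsilon_1$. By Hoeffding's inequality, the event $\{|d_i|\le\epsilon_1,\ |c_{ij}|>\epsilon_2\}$ has conditional probability at most $2\exp(n(C\epsilon_1^2+C\epsilon_0+o(1)-2\epsilon_2^2))$. So $\|W\|_\square$, all $d_i$ and all $c_{ij}$ are arbitrarily small with overwhelming probability.

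For $F\ne K_2$, the average $x_F^{ab}(i,j)$ either has an edge containing no root, or equals a non-constant monomial in $d_i,d_j,c_{ij}$ up to $O(1/n)$. Step 1 follows from \eqref{eq:DU} and (R1).

\emph{Step 2.} In $x_F^{ab}(i,j)$, replace the factors $W$ by $\Gamma$ one at a time. Each replacement changes the average by a quantity $Q$ as in Lemma~\ref{lem:moment}, with $\theta=C/n$. Indeed, $|\Delta_e\Gamma_{e'}|\le C/n$ for all $e,e'$, and a given pair $e\ne ij$ is used by a proportion $O(1/n)$ of the injections. After the replacements, graphs with at least three edges contribute $O(\|\Gamma\|^2)$ to \eqref{eq:DU}. With $\bar\Gamma_i=\frac1n\sum_{j\ne i}\Gamma_{ij}$ and $\bar\Gamma=\frac1n\sum_i\bar\Gamma_i$, we get
\[
\Gamma_{ij}=\alpha(\bar\Gamma_i+\bar\Gamma_j)+(\gamma-2\alpha)\bar\Gamma+O(\|\Gamma\|^2)+O_\prec(n^{-1/2}).
\]
Averaging over both indices bounds $(1-\gamma)\bar\Gamma$ by the error terms. Averaging over $j$ then bounds $(1-\alpha)\bar\Gamma_i$. By (R4), $\|\Gamma\|\le C\|\Gamma\|^2+O_\prec(n^{-1/2})$, and Step 1 allows us to absorb the quadratic term.
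\end{proof}

For a set $S$ of pairs of bounded size, define
\[
\|f\|_S=\sum_{S'\subseteq S}n^{|S'|/2}\max|\Delta_{S'}f|,
\]
where the maximum is over the values of $(A_e)_{e\in S}$. The Leibniz rule gives $\|f_1f_2\|_S\le C\|f_1\|_S\|f_2\|_S$. If $y$ is bounded, $\|y\|_S\prec\theta\le1$ and $\phi$ is smooth, then $\|\phi(y)-\phi(0)\|_S\prec\theta$. This follows from the chain rule applied to the multilinear extension of $y$.

\begin{lemma}\label{lem:forest}
If $S$ is a forest and $\|f\|_S\prec\theta$, where $\theta\ge n^{-C}$ is deterministic, then $\bbE[W_Sf]\prec\theta n^{-|S|/2}$.
\end{lemma}

\begin{proof}
Condition on the pairs outside $S$, and let $\tilde U$ be $U$ minus its $\bbP_p$-average over the pairs in $S$. Then $\tilde U$ is bounded and $\|\tilde U\|_S\prec1$. For $|S'|=1$ this uses Lemma~\ref{lem:field}. For $|S'|\ge2$ it uses \eqref{eq:DU} and $v(S')\ge|S'|+1$. The conditional expectation of $W_Sf$ is
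\[
\frac{\bbE_p[W_Sfe^{\tilde U}]}{\bbE_p[e^{\tilde U}]}=\frac{\sigma^{2|S|}\Delta_S(fe^{\tilde U})}{\bbE_p[e^{\tilde U}]}.
\]
The denominator is at least $1$, and $\|fe^{\tilde U}\|_S\prec\theta$.
\end{proof}

\begin{lemma}\label{lem:rank}
For each fixed $F$, we have $x_F,\,x_F^a(i)\prec n^{-\rk(F)/2}$ and $x_F^{ab}(i,j)\prec n^{-(\rk(F)-1)/2}$. Moreover $d_i,c_{ij}\prec n^{-1/2}$, $\bar d\prec1/n$, $U_i\prec1$, and, with $\kappa=6\sigma^2u_\triangle$,
\begin{align}
\Gamma_{ij}&=\alpha(d_i+d_j)+\kappa c_{ij}+O_\prec(1/n),\label{eq:Gamma}\\
(1-\alpha)d_i&=\frac1n\sum_{k\ne i}\Xi_{ik}+O_\prec(1/n).\label{eq:deg}
\end{align}
\end{lemma}

\begin{proof}
Take a spanning forest of $F$. In the two-rooted case choose one containing $ab$, and delete $ab$. Let $r$ be the number of remaining edges. Orient each tree towards its root, or towards an arbitrary vertex if it has no root. Then $r$ non-root vertices each own one outgoing edge.

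Expand the $2k$-th moment as an average over $2k$ injections. The tuples whose images contain $l$ fewer vertices than the maximum have proportion $O(n^{-l})$. For such a tuple, at most $2l$ non-root vertices share their image with another vertex. The edges owned by the remaining vertices occur exactly once in the product. Their images form a forest, since a cycle among them would be directed and would lie in a single copy of $F$. By Lemma~\ref{lem:forest}, these tuples contribute $O_\prec(n^{-l}n^{-(2kr-2l)/2})=O_\prec(n^{-kr})$. This proves the first assertions, and with them the bounds on $d_i$, $c_{ij}$ and $U_i$.

The graphs of rank two are $\wedge$, $2K_2$ and $\triangle$. So \eqref{eq:DU} gives \eqref{eq:Gamma} with the extra term $(\gamma-2\alpha)\bar d$. Also $\frac1n\sum_{j\ne i}c_{ij}\prec1/n$, being a rooted average of rank two up to a factor $1+O(1/n)$. Averaging over $j$ gives \eqref{eq:deg} with the extra term $(\gamma-\alpha)\bar d$. Averaging again gives $(1-\gamma)\bar d=n^{-2}\sum_{i\ne k}\Xi_{ik}+O_\prec(1/n)$. By \eqref{eq:DU}, $\sum_{e'}|\Delta_e\Gamma_{e'}|\le C$, so Lemma~\ref{lem:moment} applies to this sum with $\theta=C/n^2$. Hence $\bar d\prec1/n$, and the extra terms can be dropped.
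\end{proof}

\begin{lemma}\label{lem:row}
Let $\br=(H_{ik})_{k\ne i}$. If the matrix $B$ and the vector $\by$ are functions of $A^{(i)}$, then
\[
\br^\top B\br-\tfrac1n\Tr B\prec\tfrac1n\|B\|_F,\qquad\br^\top\by\prec n^{-1/2}\|\by\|.
\]
\end{lemma}

\begin{proof}
Under $\bbP_p$, either bound is exceeded by a factor $n^\epsilon$ with conditional probability at most $C\exp(-cn^\epsilon)$, by the Hanson--Wright \cite{RV13} and Hoeffding inequalities. Since $U_i\le n^{\epsilon/2}$ with overwhelming probability, \eqref{eq:cavity} completes the proof.
\end{proof}

\subsection{The ANOVA residual}
Let $\bv=\bone/\sqrt n$ and $P=I-\bv\bv^\top$. Let $M$ be the compression of $H$ to $\bone^\perp$, with eigenvalues $\mu_1\ge\dots\ge\mu_{n-1}$ and orthonormal eigenvectors $\bu_a$. Functions of $M$ are extended by zero on $\bv$. Put
\[
G(z)=(M-z)^{-1},\qquad m_n=\tfrac1n\Tr G,\qquad\bb=PH\bv,\qquad\delta=n^{-1/14}.
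\]
Note that $(H\bv)_i=d_i/\sigma$. By \eqref{eq:deg} and Lemma~\ref{lem:moment}, $\bbE\|\bb\|^2=O(1)$.

\begin{lemma}\label{lem:weak}
With overwhelming probability, for all $z$ with $|\Re z|\le3$ and $n^{-7/10}\le\Im z\le1$,
\[
|m_n|\le C,\qquad|m_n^2+zm_n+1|+\max_i|G_{ii}-m_n|\le C\delta^2 .
\]
The same holds if a deterministic diagonal matrix with entries $O(n^{-1/2})$ is added to $H$.
\end{lemma}

\begin{proof}
Let $\eta=\Im z$. The space $\bone^\perp$ is the orthogonal sum of the line through $P\be_i$ and the space $\{x\perp\bone:x_i=0\}$. Let $G^{(i)}$ be the resolvent of the compression of $H$ to the latter; it is a function of $A^{(i)}$.

Off coordinate $i$, the vector $HP\be_i$ equals $(1-\frac1n)\br-\by$, where $y_k=\frac1n\sum_{l\ne i}H_{kl}$. The vector $\by$ is a function of $A^{(i)}$, and $\|\by\|\prec n^{-1/2}$. Hence $\by^\top G^{(i)}\by$ and $\br^\top G^{(i)}\by$ are $O_\prec(1/(n\eta))$. Also $(PHP)_{ii}\prec n^{-1/2}$. Interlacing gives $|\Tr G^{(i)}-\Tr G|\le C/\eta$, and we have $\|G^{(i)}\|_F^2=\Im\Tr G^{(i)}/\eta$. The Schur complement formula and Lemma~\ref{lem:row} now give
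\[
\frac1{G_{ii}}=-z-m_n+\epsilon_i,\qquad\epsilon_i\prec\sqrt{\frac{1+\Im m_n}{n\eta}} .
\]
These estimates are unaffected by the added diagonal. A union bound over a fine grid makes them simultaneous in $z$. Since $(n\eta)^{-1/2}\le n^{-3/20}$, we may assume that $|\epsilon_i|\le\delta^2\sqrt{1+\Im m_n}$.

If $\Im m_n>2$, then $|G_{ii}|\le2/\Im m_n<1$ for all $i$, which is absurd. So $\epsilon_i=O(\delta^2)$. Wherever $|z+m_n|\ge1/100$, both $G_{ii}$ and $m_n$ equal $-1/(z+m_n)+O(\delta^2)$, and the lemma follows. The equality $|z+m_n|=1/100$ is impossible, as it would force both $|m_n|\ge99$ and $|m_n|\le5$. Since $|z+m_n|\ge1$ when $\eta=1$, continuity finishes the proof.
\end{proof}

Let $\partial_{ij}$ be the derivative in the direction $\be_i\be_j^\top+\be_j\be_i^\top$, also for $i=j$. A \emph{local perturbation} of $H$ changes a bounded number of entries by $O(n^{-1/2})$ each, preserving symmetry.

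\begin{definition}
A smooth function $f$ of $H$ is \emph{admissible} if it depends only on $PHP$, and if $f$ and each of its partial derivatives are bounded by a power of $n$ and are $O_\prec(\delta)$, uniformly over local perturbations.
\end{definition}

Since $P\bone=0$ and changing $A_e$ moves $H_e$ by $h$, an admissible $f$ satisfies
\begin{equation}\label{eq:anova}
\sum_{k=1}^n\partial_{ik}f=0,\qquad\|f\|_S\prec\delta .
\end{equation}
The first identity expresses that $f$ does not see the vertex effects.

\begin{lemma}\label{lem:deriv}
Let $\varphi(x)=\eta^{-1}\varphi_0((x-E)/\eta)$, where $\varphi_0\in C_c^\infty(\mathbb R)$ is fixed, $E=\pm2+O(n^{-1/2})$ and $n^{-7/10}\le\eta\le n^{-2/5}$. Then the entries of $\varphi(M)$ are admissible, and $\Tr|\varphi(M)|\prec n\delta$. This remains true with the diagonal of Lemma~\ref{lem:weak} added.
\end{lemma}

\begin{proof}
At $z=E+\mathrm i\eta$, Lemma~\ref{lem:weak} gives $|m_n\pm1|^2\le C\delta^2$, so $\Im G_{ii}(z)\le C\delta$. It also bounds $G_{ii}(E+\mathrm i\eta')$ for all $\eta'\in[\eta,1]$. A dyadic decomposition yields
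\begin{equation}\label{eq:weights}
\sum_{\mu_a\in\operatorname{supp}\varphi}\frac{u_a(i)^2}{\eta}\le C\delta,\qquad\sum_a\frac{u_a(i)^2}{|\mu_a-E|+\eta}\le C\log n .
\end{equation}
By Cauchy--Schwarz, all entries of $G(E+\mathrm i\eta')$ are $O(\log n)$. By the resolvent expansion, a local perturbation changes them by $O(n^{-1/2}\log^2n)$. So \eqref{eq:weights} holds for local perturbations as well.

Consider a derivative of order $k\ge0$ of an entry of $\varphi(M)$. Let $\rho_a$ be the sum of $u_a(i)^2$ over the boundedly many indices $i$ involved. By Lemma~\ref{lem:divided}, the derivative is at most
\[
C\Big(\sum_{\mu_a\in\operatorname{supp}\varphi}\frac{\rho_a}\eta\Big)\Big(\sum_a\frac{\rho_a}{|\mu_a-E|+\eta}\Big)^k\le C\delta\log^kn .
\]
The left side is always $O(\eta^{-k-1})$. Summing the first bound in \eqref{eq:weights} over $i$ gives the trace bound.
\end{proof}

\begin{lemma}\label{lem:decouple}
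Let $f$ be admissible and $i\ne j$. Then
\[
\bbE[d_if],\ \bbE[c_{ij}f]\prec\frac\delta n,\qquad
\bbE[d_id_jf],\ \bbE[d_ic_{ij}f],\ \bbE\Big[\Big(c_{ij}^2-\frac{\sigma^4}n\Big)f\Big]\prec\frac\delta{n^{3/2}} .
\]
Consequently, if $Y=PYP$ has admissible entries, then $\bbE[\bb^\top Y\bb]\prec n^{1/2}\delta$.
\end{lemma}

\begin{proof}
We have $\pi_{ik}(1-\pi_{ik})\Delta_{ik}f=\sigma^2h\,\partial_{ik}f+O_\prec(\delta/n)$. So \eqref{eq:deg} and \eqref{eq:stein} give
\[
(1-\alpha)\bbE[d_if]=\frac{\sigma^2h}n\sum_{k\ne i}\bbE[\partial_{ik}f]+O_\prec(\delta/n),
\]
and the sum is $O_\prec(\delta)$ by \eqref{eq:anova}. Repeat this with $d_jf$ in place of $f$. For $k\ne j$ the factor $d_j\prec n^{-1/2}$ does not depend on $A_{ik}$, and the term $k=j$ contributes $O_\prec(\delta/n^2)$. This bounds $\bbE[d_id_jf]$.

The other three bounds follow from Lemma~\ref{lem:forest}. Each term of $c_{ij}$ is a forest with two edges. In $d_ic_{ij}$ and $c_{ij}^2$, all but a proportion $O(1/n)$ of the terms contain a forest with three edges, each occurring once. In the remaining terms substitute $W_e^2=\sigma^2+(1-2p)W_e$. Each resulting monomial contains an edge and gains a factor $n^{-1/2}$, except for the constant $\sigma^4(n-2)/n^2$ in $c_{ij}^2$.

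Finally, $\bb^\top Y\bb=\sigma^{-2}\sum_{i,j}d_id_jY_{ij}$, and the diagonal terms add up to $O_\prec(\delta)$.
\end{proof}

\subsection{Covariances with subgraph statistics}
Fix a sign $\pm$, real numbers $\ell_1,\dots,\ell_K$, and a bounded function $\Phi$ on $\mathbb R^K$ with bounded derivatives of all orders. Fix a smooth non-decreasing $\chi$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. For a deterministic shift $\varsigma=O(n^{-1/2})$, define
\begin{equation}\label{eq:Theta}
\Theta=\Phi(N_1,\dots,N_K),\qquad N_l=\sum_a\chi\Big(n^{7/10}\big(\pm(\mu_a-\varsigma)-2-\ell_ln^{-2/3}\big)\Big).
\end{equation}
Then $\partial_{ij}\Theta=2Y_{ij}$ and $\partial_\varsigma\Theta=-\Tr Y$, where $Y=\sum_l(\partial_l\Phi)\,\varphi_l(M)$ and each $\varphi_l$ is as in Lemma~\ref{lem:deriv}. So all derivatives of $\Theta$ in $H$ of positive order are admissible, and $\Tr Y\prec n\delta$.

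\begin{proposition}\label{prop:cov}
Let $\varrho(F)=n^2\Cov(\Theta,x_F)$. Then
\[
\varrho(K_2)\prec n\delta,\qquad\varrho(\triangle)=6\sigma^4h\,\bbE\Tr Y+O_\prec(\delta),
\]
and $\varrho(F)\prec\delta$ for every other fixed graph $F$.
\end{proposition}

For a copy of $F$ in the complete graph and an edge $e=ij$ of that copy, put
\[
\cS(F,e)=n^2\,\bbE[\Xi_eW_{F-e}\Theta].
\]
We estimate these terms first.

\begin{lemma}\label{lem:source}
We have $\cS(K_2,e)\prec n\delta$ and $\cS(\triangle,e)=6\sigma^4h\,\bbE\Tr Y+O_\prec(\delta)$. For all other $F$, we have $\cS(F,e)\prec\delta$ if $j$ is a leaf or if $e$ lies on a cycle.
\end{lemma}

\begin{proof}
By \eqref{eq:stein}, $\cS(F,e)=n^2\bbE[W_{F-e}\Psi_{ij}]$ with $\Psi_{ij}=\pi_e(1-\pi_e)\Delta_e\Theta$. Let $S$ be a spanning forest of $F-e$.

\emph{Cycles.} For non-empty $S'\subseteq S$ we have $v(S'\cup\{e\})-2\ge|S'|/2$. So $\|\Delta_eU\|_S\le C$ by \eqref{eq:DU}, and $\|\Psi_{ij}\|_S\prec n^{-1/2}\delta$. If $e$ lies on a cycle and $F\ne\triangle$, then $|S|=\rk(F)\ge3$. Lemma~\ref{lem:forest} gives $\cS(F,e)\prec\delta$.

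\emph{Leaves.} If $j$ is a leaf, then $S\cup\{e\}$ is a forest. Now \eqref{eq:DU} and Lemma~\ref{lem:field} give $\|\Delta_eU\|_S\prec n^{-1/2}$. Together with Taylor's formula, this yields
\[
\|\Psi_{ij}-\sigma^2h\,\partial_{ij}\Theta\|_S\prec\delta/n .
\]
By symmetry we may average over all positions of $j$ outside the rest of $F$. By the first identity in \eqref{eq:anova}, which also holds for $\Theta$, the average of $\partial_{ij}\Theta$ is a sum of boundedly many admissible functions with coefficients $O(1/n)$. So the average of $\Psi_{ij}$ has norm $O_\prec(\delta/n)$, and
\[
\cS(F,e)\prec n\delta\,n^{-(\rk(F)-1)/2}.
\]
This settles $K_2$ and all graphs of rank at least three.

\emph{Rank two.} By symmetry, replace $W_{F-e}$ by $Z=x_F^{ab}(i,j)$, which does not depend on $A_e$. For $F=2K_2$ we have $Z=\bar d+O_\prec(n^{-3/2})$. The error contributes $O_\prec(\delta)$. So does the main term, because $\bar d\prec1/n$ and the average of $\Psi_{ij}$ over $j$ is $O_\prec(\delta/n)$.

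For the two-star, $Z=\frac n{n-2}(d_i-W_{ij}/n)$, and for the triangle, $Z=\frac n{n-2}c_{ij}$. In both cases $Z\prec n^{-1/2}$. Taylor's formula gives
\[
\Delta_e\Theta=h\,\partial_e\Theta+\tfrac12(1-2A_e)h^2\partial_e^2\Theta+O_\prec(h^3\delta).
\]
By \eqref{eq:stein} we may replace $A_e$ by $\pi_e$ in the second term, at the cost of an error of the same order in expectation. Inserting \eqref{eq:Gamma}, we obtain
\begin{align}
\cS(F,e)=n^2\,\bbE\Big[Z\Big\{\sigma^2h\,\partial_e\Theta&+(1-2p)h\,(\alpha d_i+\alpha d_j+\kappa c_{ij})\,\partial_e\Theta\notag\\
&+\tfrac12\sigma^2(1-2p)h^2\,\partial_e^2\Theta\Big\}\Big]+O_\prec(\delta).\label{eq:ranktwo}
\end{align}
For $k=0,1,2$, symmetry in $j$ and \eqref{eq:anova} give
\begin{equation}\label{eq:symm}
\bbE[d_i^k\,\partial_{ij}\Theta]=-\frac{\bbE[d_i^k\,\partial_{ii}\Theta]}{n-1}\prec n^{-1-k/2}\delta .
\end{equation}
For the two-star, the part $W_{ij}/n$ of $Z$ contributes $O_\prec(\delta)$. For the first term in braces this is Lemma~\ref{lem:forest}, and the other terms in braces are $O_\prec(\delta/n)$. The part $d_i$ contributes $O_\prec(\delta)$ by \eqref{eq:symm} and Lemma~\ref{lem:decouple}.

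For the triangle, the same two results bound every term of \eqref{eq:ranktwo} except the first by $O_\prec(\delta)$. Since $c_{ij}=\sigma^2(H^2)_{ij}$, symmetry gives
\[
\cS(\triangle,e)=\big(1+O(1/n)\big)\,2\sigma^4h\,\bbE\sum_{i\ne j}(H^2)_{ij}Y_{ij}+O_\prec(\delta).
\]
Now $(H^2)_{ii}=1+O_\prec(n^{-1/2})$ and $PH^2P=M^2+\bb\bb^\top$. Hence
\[
\sum_{i\ne j}(H^2)_{ij}Y_{ij}=\Tr\big((M^2-1)Y\big)+\bb^\top Y\bb+O_\prec(n^{1/2}\delta).
\]
On the support of each $\varphi_l$ we have $x^2-1=3+O(n^{-1/2})$. So the trace is $3\Tr Y+O_\prec(n^{1/2}\delta)$ by Lemma~\ref{lem:deriv}. Lemma~\ref{lem:decouple} handles $\bb^\top Y\bb$, and multiplying by $2\sigma^4h$ proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cov}]
If $\rk(F)\ge5$, then $\varrho(F)\prec n^{-1/2}\le\delta$ by Lemma~\ref{lem:rank}. Only finitely many graphs remain. Let $\varrho_*$ be the largest value of $|\varrho(F)|$ among them.

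Fix a copy of $F$ and an edge $e=ij$. By symmetry, and since $\bbE[\Xi_eW_{F-e}]=0$,
\[
\varrho(F)=\cS(F,e)+n^2\Cov(\Theta,\Gamma_eW_{F-e}).
\]
Replace $\Gamma_e=g(\Delta_eU)$ by its Taylor polynomial of degree four in $\Delta_eU$. By Lemma~\ref{lem:field}, the error in $\varrho(F)$ is $O_\prec(n^{-1/2})$. Expand the powers of $\Delta_eU$ using \eqref{eq:DU}. This gives averages over placements of new vertices.

Placements in which new vertices meet each other or $V(F)$ have proportion $O(1/n)$. After the substitution $W_{e'}^2=\sigma^2+(1-2p)W_{e'}$, they contribute $O_\prec(\delta+\varrho_*/n)$. So do the terms containing $u_{K_2}$, by (R1).

Every other term is a bounded multiple of $\varrho(F')$, where $F'$ is obtained from $F-e$ by attaching rooted graphs at $i$ and $j$ using new vertices. We always have $v(F')\ge v(F)$. Indeed, at least one new vertex appears, and if both $i$ and $j$ become isolated then at least two do. Also $e(F')>e(F)$, with three exceptions coming from the linear term of $g$. In these, $e$ is replaced by a pendant edge at $i$, a pendant edge at $j$, or an isolated edge. Call the resulting graphs $F^i$, $F^j$ and $F^0$. Then
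\begin{align}
\varrho(F)=\cS(F,e)&+\alpha\big(\varrho(F^i)+\varrho(F^j)\big)+(\gamma-2\alpha)\varrho(F^0)\notag\\
&+\sum_{e(F')>e(F)}O\big(|\varrho(F')|\big)+O_\prec(\delta+\varrho_*/n).\label{eq:hierarchy}
\end{align}

We claim that $\varrho(F)\prec\delta+\varrho_*/n$ whenever $v(F)\ge4$. Use downward induction on $e(F)$. Among graphs with a given number of edges, treat the following three cases in order. Lemma~\ref{lem:source} gives $\cS(F,e)\prec\delta$ in each.
\begin{enumerate}
\item If $F$ has an isolated edge, take it as $e$. Then $F^i=F^j=F^0=F$, and \eqref{eq:hierarchy} bounds $(1-\gamma)\varrho(F)$.
\item Otherwise, if $F$ has a leaf $j$, take $e$ to be its edge. Then $F^i=F$, and $F^j=F^0$ falls under case (1). So \eqref{eq:hierarchy} bounds $(1-\alpha)\varrho(F)$.
\item Otherwise, take $e$ on a cycle. Then $F^i$, $F^j$ and $F^0$ fall under the first two cases.
\end{enumerate}
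By (R4), this proves the claim.

For $F=\wedge$, every graph on the right of \eqref{eq:hierarchy} has at least four vertices, except for $F^i=\wedge$. So the two-star satisfies the same bound. For $F=\triangle$, all of them have at least four vertices, so
\[
\varrho(\triangle)=\cS(\triangle,e)+O_\prec(\delta+\varrho_*/n)\prec n^{1/2}\delta+\varrho_*/n .
\]
For $F=K_2$ we then get $(1-\gamma)\varrho(K_2)\prec n\delta+\varrho_*/n$. Altogether $\varrho_*\prec n\delta$, and the proposition follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:edge}}

\begin{proof}
\emph{Step 1: switching off the interaction.}
Let $\bbE^{(s)}$ refer to the model with $sU$ in place of $U$, and let $\Theta_s$ be \eqref{eq:Theta} with $\varsigma=s\tau h$. By Proposition~\ref{prop:cov} and (R1), uniformly in $s\in[0,1]$,
\[
\frac{d}{ds}\bbE^{(s)}\Theta_s=\Cov^{(s)}(\Theta_s,U)-\tau h\,\bbE^{(s)}\Tr Y
=(6\sigma^4u_\triangle-\tau)\,h\,\bbE^{(s)}\Tr Y+O_\prec(\delta)=O_\prec(\delta).
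\]
Hence $\bbE\Theta_1-\bbE_p\Theta_0\to0$.

\emph{Step 2: independent entries.}
Under $\bbP_p$, give $H$ independent diagonal entries with the same law as its other entries, and call the result $\tilde H$. Insert these entries one at a time. The first order terms have mean zero, and by Lemma~\ref{lem:deriv} each insertion changes $\bbE_p\Theta_0$ by $O_\prec(\delta/n)$. So we may work with the compression of $\tilde H$.

Let $x=\pm(2+\ell n^{-2/3})$ with $\ell$ fixed, let $\eta=n^{-2/3}$, and put $q(z)=\bv^\top(\tilde H-z)^{-1}\bv$. By Lemma~\ref{lem:wigner}(i), the distance from $x$ to the spectrum of $\tilde H$ exceeds $\epsilon\eta$ with probability $1-o(1)$, as $n\to\infty$ and then $\epsilon\to0$. On this event,
\[
|q(x)-q(x+\mathrm i\eta)|\le C_\epsilon\,\Im q(x+\mathrm i\eta).
\]
Lemma~\ref{lem:wigner}(ii) now gives $q(x)\convp\mp1$. By Lemma~\ref{lem:inertia}, $\tilde H$ and its compression have the same number of eigenvalues beyond $x$ with probability tending to one. So the compression has GOE edge statistics.

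The variable $N_l$ lies between the numbers of eigenvalues beyond two thresholds that differ by $n^{-7/10}=o(n^{-2/3})$. Take $\Phi$ to be a product of smooth cut-off functions, and use the continuity of the laws of the $\xi_a$. Steps 1 and 2 then show that, in the original model,
\begin{equation}\label{eq:M}
n^{2/3}(\mu_a-\tau h-2)_{a\le K}\convd(\xi_a)_{a\le K},\qquad-n^{2/3}(\mu_{n-a}-\tau h+2)_{a\le K}\convd(\xi_a)_{a\le K}.
\end{equation}

\emph{Step 3: from $M$ to $A$.}
The matrix $B=h(A+pI)=H+(p\sqrt n/\sigma)\bv\bv^\top$ also has compression $M$. At $x=\tau h\pm(2+\ell n^{-2/3})$, its Schur complement is
\[
p\sqrt n/\sigma+\bv^\top H\bv-x-\bb^\top G(x)\bb,
\]
and $\bv^\top H\bv\prec n^{-1/2}$. Let $\varphi_\eta$ be as in Lemma~\ref{lem:deriv}, with $E=x$ and $\varphi_0\ge\mathbf 1_{[-2,2]}$. Summing over dyadic $\eta\in[n^{-2/3},n^{-2/5}]$ and using Lemma~\ref{lem:decouple}, we get
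\[
\bbE\sum_a\frac{\langle\bu_a,\bb\rangle^2}{|\mu_a-x|+n^{-2/3}}\le C\sum_\eta\bbE[\bb^\top\varphi_\eta(M)\bb]+Cn^{2/5}\,\bbE\|\bb\|^2\prec n^{1/2}\delta+n^{2/5}.
\]
By \eqref{eq:M}, $n^{-2/3}/\min_a|\mu_a-x|$ is tight. Hence $\bb^\top G(x)\bb=o_P(\sqrt n)$, and the Schur complement is positive with probability tending to one. On that event, Lemma~\ref{lem:inertia} shows that $B$ has one more eigenvalue above $x$ than $M$ has, and equally many below $x$. So \eqref{eq:M} holds with $\lambda_{a+1}(B)$ and $\lambda_{n+1-a}(B)$ in place of $\mu_a$ and $\mu_{n-a}$. Since $A=\sigma\sqrt n\,B-pI$, the theorem follows from Lemma~\ref{lem:reduction}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:bbp}}

\begin{proof}
The semi-circle law and the limits of $\lambda_2(H)$ and $\lambda_{n-1}(H)$ follow from Lemma~\ref{lem:weak}, \eqref{eq:M} and interlacing.

Fix $z$ with $\Im z>0$. Put $R=(H-z)^{-1}$, $\by=R\bv$, $q=\bv^\top R\bv$ and $\bar R=\frac1n\Tr R$. Let $R^{(i)}$ be the resolvent of $H$ with vertex $i$ removed, and let $\bv^{(i)}$ be $\bv$ without its $i$-th coordinate. The Schur complement formula and Lemma~\ref{lem:row} give
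\[
y_i=R_{ii}\big(n^{-1/2}-\br^\top R^{(i)}\bv^{(i)}\big)\prec n^{-1/2}.
\]
Since $\|R\|\le1/\Im z$, this bound persists under local perturbations, and it holds for all derivatives of $y_i$. Define
\[
D=(1-\alpha)(1+zq)+\bar R\,q .
\]
Then $D$ is bounded, and its derivatives of positive order are $O_\prec(1/n)$. From $1+zq=\sigma^{-1}\sum_jd_jy_j$ and \eqref{eq:deg},
\[
D=\frac1{\sigma n}\sum_{i\ne j}\Xi_{ij}y_j+\bar R\,q+O_\prec(n^{-1/2}).
\]
Multiply by $\overline D$ and apply \eqref{eq:stein}, followed by Taylor's formula and Lemma~\ref{lem:field}. This gives
\[
\bbE|D|^2=\bbE\Big[\Big(n^{-3/2}\sum_{i\ne j}\partial_{ij}y_j+\bar R\,q\Big)\overline D\Big]+O_\prec(n^{-1/2}).
\]
Here $\partial_{ij}y_j=-R_{jj}y_i-R_{ji}y_j$. Up to diagonal terms of total size $O_\prec(1/n)$, the first part sums to $-\bar R\,q$ and the second to $-n^{-1}\sum_jy_j^2=O(1/n)$. Hence $\bbE|D|^2\to0$. Writing $\alpha_*=\lim\alpha$, we conclude that
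\[
q(z)\convp-\Big(z+\frac{\msc(z)}{1-\alpha_*}\Big)^{-1}.
\]
So the spectral measure $\nu_n$ of $H$ at $\bv$ converges weakly in probability to the probability measure $\nu$ with this Stieltjes transform.

For real $x=w+1/w$ with $|w|>1$, we have $\msc(x)=-1/w$. The bracket above vanishes exactly when $w^2=\alpha_*/(1-\alpha_*)$. Thus $\nu$ has no mass outside $[-2,2]$ if $\alpha_*\le1/2$. If $\alpha_*>1/2$, its mass outside $[-2,2]$ consists of two atoms at $\pm\Lambda(\alpha_*)$. The atoms, together with interlacing and \eqref{eq:M}, show that $\lambda_1(H)\ge\Lambda(\alpha_*)-o_P(1)$ and $\lambda_n(H)\le-\Lambda(\alpha_*)+o_P(1)$.

Conversely, let $x$ be an eigenvalue of $H$ at distance at least $\epsilon$ from the spectrum of $M$. Its eigenvector is proportional to $\bv-G(x)\bb$, so $\nu_n(\{x\})\ge(1+\|\bb\|^2/\epsilon^2)^{-1}$. As $\|\bb\|$ is tight, with probability tending to one such an $x$ lies within $\epsilon$ of the support of $\nu$. This gives the reverse inequalities, and Lemma~\ref{lem:reduction} completes the proof.
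\end{proof}

\appendix
\section{Auxiliary results}\label{sec:aux}

The first lemma is the large deviation upper bound of Chatterjee and Varadhan \cite{CV11}, combined with Varadhan's lemma. Its last sentence is \cite[Theorem 3.2]{CD13}.

\begin{lemma}\label{lem:ldp}
Fix $p\in(0,1)$. Let $\mathcal T$ be a continuous function on the compact space of graphons modulo relabelling, with the cut metric, and let $\mathcal C$ be a non-empty closed set. Then
\[
\limsup_{n\to\infty}\frac1{n^2}\log\bbE_p\big[e^{n^2\mathcal T(A)}\mathbf 1_{\mathcal C}(A)\big]\le\max_{f\in\mathcal C}\Big(\mathcal T(f)-\frac12\int I_p(f)\Big),
\]
and the maximum is attained. Under \eqref{eq:ergm}, the cut distance from $A$ to the set of maximisers of $\cV$ tends to zero in probability.
\end{lemma}

The next lemma is a special case of \cite[Theorem 2.7]{BEY14} and \cite[Theorem 2.12]{BEKYY14}.

\begin{lemma}\label{lem:wigner}
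Let $\tilde H$ be real symmetric. Suppose that its entries on and above the diagonal are independent and centred, have variance $1/n$, and are bounded by $Cn^{-1/2}$.
\begin{enumerate}
\item[(i)] For fixed $K$, $n^{2/3}(\lambda_a(\pm\tilde H)-2)_{a\le K}\convd(\xi_a)_{a\le K}$.
\item[(ii)] For a deterministic unit vector $\bv$, $|\Re z|\le3$ and $\Im z=n^{-2/3}$, we have $\bv^\top(\tilde H-z)^{-1}\bv-\msc(z)\prec n^{-1/6}$.
\end{enumerate}
\end{lemma}

The following is Sylvester's law of inertia applied to a block factorisation.

\begin{lemma}\label{lem:inertia}
Let $B$ be symmetric, let $M$ be its compression to $\bv^\perp$, and put $\bb=PB\bv$. For real $x$ outside the spectrum of $M$, define $\mathfrak s=\bv^\top B\bv-x-\bb^\top(M-x)^{-1}\bb$. The numbers of eigenvalues of $B$ above and below $x$ exceed those of $M$ by $\mathbf 1_{\{\mathfrak s>0\}}$ and $\mathbf 1_{\{\mathfrak s<0\}}$ respectively. If $B-x$ is invertible and $q=\bv^\top(B-x)^{-1}\bv\ne0$, then $x$ lies outside the spectrum of $M$ and $\mathfrak s=1/q$.
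\end{lemma}

\begin{lemma}\label{lem:divided}
Let $\varphi(x)=\eta^{-1}\varphi_0((x-E)/\eta)$ with $\varphi_0\in C_c^\infty(\mathbb R)$, and let $\varphi^{[k]}$ be its $k$-th divided difference. The derivative of $\varphi(M)$ in the directions $V_1,\dots,V_k$ is the sum, over all orderings of the $V_l$, of
\[
\sum_{a_0,\dots,a_k}\varphi^{[k]}(\mu_{a_0},\dots,\mu_{a_k})\,\bu_{a_0}\Big(\prod_{l=1}^k\bu_{a_{l-1}}^\top V_l\bu_{a_l}\Big)\bu_{a_k}^\top .
\]
Moreover, $\varphi^{[k]}(x_0,\dots,x_k)$ vanishes unless some $x_l\in\operatorname{supp}\varphi$, and
\[
|\varphi^{[k]}(x_0,\dots,x_k)|\le C\prod_{l=0}^k\frac1{|x_l-E|+\eta},
\]
where $C$ depends only on $k$ and $\varphi_0$.
\end{lemma}

\begin{proof}
The first assertion is the classical Daleckii--Krein formula, and the vanishing is immediate from the definition of divided differences. For the bound, rescale so that $E=0$, $\eta=1$ and $\operatorname{supp}\varphi\subseteq[-r,r]$. We prove it by induction on $k$, with a constant $C_{k,r}\|\varphi\|_{C^k}$. The case $k=0$ is clear. If all $|x_l|\le r+1$, use the mean value theorem. Otherwise, by symmetry, assume $|x_k|>r+1$ and put $\tilde\varphi(x)=\varphi(x)/(x-x_k)$. Then $\varphi^{[k]}(x_0,\dots,x_k)=\tilde\varphi^{[k-1]}(x_0,\dots,x_{k-1})$ and $\|\tilde\varphi\|_{C^{k-1}}\le C_{k,r}\|\varphi\|_{C^k}/(1+|x_k|)$.
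\end{proof}

\end{document}
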